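\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

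\begin{document}
\title{Non-vanishing of triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give lower bounds for the rank of certain matrices of shifted convolution sums, and use them to count non-vanishing central values. For any two fixed newforms $f$ and $g$ with trivial character, we show that
$$
	\#\left\{u \;:\; t_u\le T,\ L\left(\tfrac12, f\times g\times u\right)\neq 0\right\} \gg T^{13/12-\epsilon},
$$
where $u$ runs over Maass newforms of bounded level with spectral parameter $t_u$. This exceeds the square root of the size of the family. The result holds in the weight aspect as well, and has a version in intervals as short as $T^\epsilon$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper develops a way of counting non-vanishing central values that does not pass through their moments, and applies it to triple product $L$-functions in which one of the three forms varies. The customary approach, carried out for Rankin-Selberg convolutions in \cite{KMV02}, compares a first moment with a second. For triple products the second moment is out of reach, since a bound of the expected size would already improve on the Weyl estimate.

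We work instead with the rank of a matrix. A shifted convolution sum, viewed as a function of the shift $\ell$, is a combination of Hecke eigenvalues $\lambda_u(\ell)$ in which each form $u$ is weighted by a triple product period. This observation goes back to Selberg \cite{Sel65}. Write $\ell=nh$, and let $n$ index the rows and $h$ the columns. Then each $u$ contributes a matrix of rank at most one, and contributes nothing if its central value vanishes. An oscillating weight confines $u$ to a short spectral interval. For small $n$ and $h$, however, the entries are short explicit sums, and a count of lattice points near conics shows that the matrix is usually far from every matrix of small rank.

We first fix notation and recall what was known.

Let $q\ge1$, and let $f$ and $g$ be cuspidal newforms with trivial character and with levels dividing $q$. Each may be holomorphic or a Maass form, and we allow $f=g$. The Hecke eigenvalues $\lambda_f(m)$, $\lambda_g(m)$ are normalized so that all $L$-functions have center $1/2$. Implied constants, and the meaning of ``large'', may depend on $f$, $g$, $q$ and $\epsilon$.

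Let $\cB^+$ be the set of Maass newforms $u$ with trivial character, level dividing $q$, and Laplace eigenvalue $1/4+t_u^2$, where $t_u\ge0$. Let $\cB^-$ be the corresponding set of holomorphic newforms, with $t_u=(k-1)/2$ if $u$ has weight $k$. Each family has $\asymp T^2$ members with $t_u\le T$. For an interval $I$, put
$$
	\cN^\pm(I):=\#\left\{u\in\cB^\pm \;:\; t_u\in I,\ L(1/2,f\times g\times u)\neq0\right\}.
$$

Reznikov \cite{Rez01} obtained infinitely many non-vanishing triple periods with two of the forms equal. Blomer, Li and Miller \cite{BLM19} showed that for a self-dual unramified cusp form $\Pi$ on $GL(4)$, the value $L(1/2,\Pi\times u)$ is non-zero for $\gg\log\log T$ Maass forms with $t_u\le T$. This covers distinct $f,g$ of level one. Larger counts depend on subconvexity. The first subconvex bound for these $L$-functions is due to Bernstein and Reznikov \cite{BR10}. The Weyl bound
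$$
	L(1/2,f\times g\times u)\ll t_u^{4/3+\epsilon}
$$
was proved in level one by Blomer, Jana and Nelson \cite{BJN23}. It was proved in \cite{ABK25} for any fixed level, when $u$ is a Maass form and $f,g$ are holomorphic of equal weight. If the cusp forms make a contribution of the expected size $T^2$ to the first moment, the Weyl bound yields $T^{2/3-\epsilon}$ non-vanishing values. We know of no larger count in the literature.

Our main result is
\begin{thm}\label{thm:main}
Fix $\epsilon>0$. For $T$ large and $T^\epsilon\le Y\le T$, and for either sign,
$$
	\cN^\pm\big([T,T+Y]\big)\ge Y^{13/12-\epsilon}.
$$
In particular, $\cN^\pm([0,T])\gg T^{13/12-\epsilon}$ for large $T$.
\end{thm}

The theorem is unconditional, and the exponent does not depend on bounds toward the Ramanujan conjecture. For $f=g$ of level one, the triple product $L$-function is the product of the entire functions $L(s,\mathrm{sym}^2f\times u)$ and $L(s,u)$, and so we obtain
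\begin{cor}\label{cor:sym}
Let $f$ be a Hecke cusp form for $SL_2(\Z)$. For $T$ large, there are $\gg T^{13/12-\epsilon}$ Hecke-Maass cusp forms $u$ for $SL_2(\Z)$ with $t_u\le T$ and
$$
	L(1/2,\mathrm{sym}^2f\times u)\,L(1/2,u)\ne0.
$$
\end{cor}
Simultaneous non-vanishing of this kind, for infinitely many $u$, was studied by Li \cite{Li09}.

\begin{rmk}
One expects $\cN^\pm([0,T])\asymp T^2$, and we do not prove this. The point of Theorem~\ref{thm:main} is that the exponent is greater than $1$. An argument that distinguishes forms only by their archimedean parameters counts distinct values of $t_u$. There are $O(T)$ such values up to $T$ in $\cB^-$, and to our knowledge no more than $T^{1+o(1)}$ are known to occur in $\cB^+$.
\end{rmk}

Theorem~\ref{thm:main} rests on the following local statement, which finds many non-vanishing values in almost every very short interval.
\begin{thm}\label{thm:local}
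Fix $0<\epsilon\le1/20$. Let $T$ be large and $T^\epsilon\le Y\le T$. Then
$$
	\cN^\pm\big([t-Y^\epsilon,t+Y^\epsilon]\big)\ge Y^{1/12-\epsilon}
$$
for all $t\in[T,T+Y]$ outside a set of measure $O(Y^{1-\epsilon/12})$.
\end{thm}

Several of our tools come from earlier work. The treatment of shifted convolution sums through the Kirillov model and Sobolev norms is that of Blomer and Harcos \cite{BH08}, who built on ideas of Motohashi and Venkatesh. Test vectors that are not pure tensors were proposed in \cite{BJN23} and used in \cite{ABK25}. The link between non-vanishing and the linear independence of Hecke translates is familiar for the winding element \cite{Mer96,Van00}, and determinants of Fourier coefficients of Rankin-Cohen brackets are used for a similar purpose in \cite{TB26}. Our lattice point count is a simple case of the determinant method of \cite{BP89}, followed by a congruence argument for conics of the kind used in \cite{HB97}.

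The remaining sections are arranged in this way. Section~\ref{s:shifted} defines our shifted convolution sums and locates their spectral support. Section~\ref{s:rank} bounds $\cN^\pm$ from below by the rank of a matrix. In Section~\ref{s:applications} we show that this rank is large and deduce Theorems~\ref{thm:local} and~\ref{thm:main}. The lattice point estimate needed there is proved in Section~\ref{s:upper}.

\section{Shifted convolution sums}\label{s:shifted}

\subsection{Spectral and Fourier expansions}

Let $G=PGL_2(\R)$, and let $\Gamma$ be the image in $G$ of the matrices in $GL_2(\Z)$ whose lower left entry is divisible by $q$. Put
$$
	b(x,y)=\sm y&x\\0&1\esm,\qquad E_0=\sm1&0\\0&-1\esm,\qquad E_+=\sm0&1\\0&0\esm,\qquad E_-=\sm0&0\\1&0\esm.
$$
The Casimir operator is
\begin{equation}\label{e:casimir}
	\Omega=-\tfrac14E_0^2+\tfrac12E_0-E_+E_-,
\end{equation}
and for a prime $n\nmid q$ the Hecke operator is
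$$
	T_nF(z)=n^{-1/2}\Big(F\big(\sm n&0\\0&1\esm z\big)+\sum_{j\bmod n}F\big(\sm1&j\\0&n\esm z\big)\Big),\qquad z\in G.
$$
It commutes with the action of $G$, and has norm at most $2\sqrt n$ on $L^2(\Gamma\backslash G)$.

We use the spectral decomposition \cite{GJ79} in the following form. There is an orthogonal decomposition into $G$-invariant subspaces
\begin{equation}\label{e:spectral}
	L^2(\Gamma\backslash G)=\C\oplus\bigoplus_uL^2_u\oplus\bigoplus_\chi L^2_\chi.
\end{equation}
Here $u$ runs over all cuspidal newforms with trivial character and level dividing $q$, and $L^2_u$ is generated by $u$ and its oldforms. On $L^2_u$ we have $T_n=\lambda_u(n)$, and $\Omega$ is a scalar $\mu_u$. For $u\in\cB^\pm$ this scalar is $1/4\pm t_u^2$. Any other $u$ is an exceptional Maass form, with $0<\mu_u<1/4$. The spaces $L^2_\chi$ make up the continuous spectrum, and are indexed by the finitely many primitive characters $\chi$ whose conductor has square dividing $q$. On $L^2_\chi$ we have
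\begin{equation}\label{e:eis}
	\Omega=\tfrac14+\br^2,\qquad T_n=\chi(n)n^{i\br}+\overline{\chi(n)}n^{-i\br},
\end{equation}
where $\br$ is a non-negative self-adjoint operator.

For a smooth vector $F\in L^2(\Gamma\backslash G)$, let $\cS(F)$ be the sum of the $L^2$ norms of $EF$, over all monomials $E$ of degree at most $2$ in $E_0,E_+,E_-$. A bounded operator commuting with $G$ increases $\cS$ by a factor of at most its norm. For $h\ge1$ define
$$
	\rho_h(F):=h^{1/2}\int_0^1F(b(x,1/h))e^{-2\pi ihx}\,dx.
$$

\begin{lem}\label{lem:rho}
We have $\rho_h(F)\ll h\,\cS(F)$. If $n$ is a prime not dividing $qh$, then $\rho_h(T_nF)=\rho_{nh}(F)$.
\end{lem}
\begin{proof}
The point $x+i/h$ is $SL_2(\Z)$-equivalent to a point of height at most $h$ in the standard fundamental domain. Hence, if $B$ is a fixed ball about the identity of $G$, the map $b(x,1/h)B\to\Gamma\backslash G$ has fibers of size $O(h)$. Sobolev's inequality on the three-dimensional ball $B$ gives $F(b(x,1/h))\ll h^{1/2}\cS(F)$, which is the first claim. For the second,
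$$
	T_nF(b(x,y))=n^{-1/2}F(b(nx,ny))+n^{-1/2}\sum_{j\bmod n}F\Big(b\Big(\frac{x+j}n,\frac yn\Big)\Big).
$$
The first term has no $h$-th Fourier coefficient, as $n\nmid h$. The $h$-th coefficient of the second is $n^{1/2}$ times the $nh$-th coefficient of $F$ at height $y/n$.
\end{proof}

We next recall the Kirillov model; see \cite[\S2]{BH08}, and \cite[\S2]{BH10} for general level. For each $K\in C_c^\infty(\R^\times)$ there is a unique smooth vector $\phi_{f,K}$ in the representation of $G$ generated by $f$ such that
$$
	\phi_{f,K}(b(x,y))=\sum_{m\ne0}\frac{\lambda_f(|m|)}{\sqrt{|m|}}K(my)e^{2\pi imx}.
$$
For $K$ supported in a fixed compact set, $\sup|\phi_{f,K}|$ is bounded by a constant times a fixed $C^j$ norm of $K$. The elements $E_0$ and $E_+$ act on $K$ as $2y\partial_y$ and $2\pi iy$. As $\Omega$ acts by $\mu_f$, it follows from \eqref{e:casimir} that $E_-$ acts as $-(2\pi i)^{-1}(y\partial_y^2+\mu_f/y)$.

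The only fact about triple product $L$-functions that we need is one direction of Jacquet's conjecture, proved by Harris and Kudla \cite{HK04}. Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $PGL_2$ over $\Q$. If $L(1/2,\pi_1\times\pi_2\times\pi_3)=0$, then $\int\phi_1\phi_2\phi_3=0$ for all $\phi_i\in\pi_i$.

\begin{lem}\label{lem:product}
There is a linear map $\Psi\mapsto F_\Psi$ from $C_c^\infty(\R^\times\times\R^\times)$ to the smooth vectors of $L^2(\Gamma\backslash G)$ with the following properties.
\begin{enumerate}
\item[(a)] We have
$$
	F_\Psi(b(x,y))=\sum_{m_1,m_2\ne0}\frac{\lambda_f(|m_1|)\lambda_g(|m_2|)}{\sqrt{|m_1m_2|}}\Psi(m_1y,m_2y)e^{2\pi i(m_1+m_2)x}.
$$
\item[(b)] There is a fixed integer $d$ such that $\cS(F_\Psi)\ll\|\Psi\|_{C^d}$ for all $\Psi$ supported in a given compact set.
\item[(c)] We have $\Omega F_\Psi=F_{\cD\Psi}$, where
$$
	\cD=y_1y_2(\partial_1-\partial_2)^2+(y_1+y_2)\Big(\frac{\mu_f}{y_1}+\frac{\mu_g}{y_2}\Big).
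$$
\item[(d)] If $L(1/2,f\times g\times u)=0$, then $F_\Psi$ is orthogonal to $L^2_u$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\Psi=K_1\otimes K_2$ put $F_\Psi=\phi_{f,K_1}\phi_{g,K_2}$. This bilinear map is continuous into the space of functions all of whose derivatives are bounded. By the kernel theorem (concretely, by expanding $\Psi$ in a double Fourier series), it extends continuously to all $\Psi$, and (b) holds. It suffices to check the other properties on pure tensors. There (a) is clear, and (d) is the theorem of Harris and Kudla. Finally, by the Leibniz rule and \eqref{e:casimir}, $\Omega$ acts on $\Psi$ as
$$
	-\big(y_1^2\partial_1^2+2y_1y_2\partial_1\partial_2+y_2^2\partial_2^2\big)
	+(y_1+y_2)\Big(y_1\partial_1^2+y_2\partial_2^2+\frac{\mu_f}{y_1}+\frac{\mu_g}{y_2}\Big),
$$
and this is $\cD$.
\end{proof}

\subsection{Definition and spectral support of an oscillating sum}

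From now on the sign $\pm$ is fixed. According to this sign, set
\begin{equation}\label{e:xi}
\begin{aligned}
	J&=[3,5], & \xi(c)&=\operatorname{arccosh}c &&\text{for }\cB^+,\\
	J&=[1/4,1/2],\quad & \xi(c)&=\arccos c &&\text{for }\cB^-.
\end{aligned}
\end{equation}
On $J$ we have $|\xi'|\asymp1$ and $(c^2-1)\xi'(c)^2=\pm1$. Fix a smooth function $V$ with $0\le V\le1$, supported in $J$ and equal to $1$ near some point $c_*$. For $\ell\ge1$ and $t\in\R$, define
\begin{equation}\label{e:D}
	D_t(\ell):=\sum_{\substack{m_1,m_2\in\Z\setminus\{0\}\\m_1+m_2=\ell}}\lambda_f(|m_1|)\lambda_g(|m_2|)\,V\Big(\frac{m_1-m_2}{\ell}\Big)\exp\Big(it\,\xi\Big(\frac{m_1-m_2}\ell\Big)\Big).
\end{equation}
Only terms with $|m_1|,|m_2|\le3\ell$ occur.

Fix $U\in C_c^\infty(0,\infty)$ with $U(1)=1$. In the coordinates $y=y_1+y_2$ and $c=(y_1-y_2)/y$, let
$$
	\Psi_t(y_1,y_2):=|y_1y_2|^{1/2}U(y)V(c)e^{it\xi(c)},\qquad F_t:=F_{\Psi_t}.
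$$
The support of $\Psi_t$ is a fixed compact subset of $\R^\times\times\R^\times$, since $J$ does not contain $1$ or $-1$. By Lemma~\ref{lem:product}(a),
\begin{equation}\label{e:Drho}
	D_t(\ell)=\ell^{1/2}\rho_\ell(F_t).
\end{equation}

\begin{prop}\label{prop:support}
Let $t,W\ge1$, and let $\Pi$ be the spectral projection of $\Omega$ onto the interval with center $1/4\pm t^2$ and radius $tW$. Then $\cS(F_t)\ll t^d$, and for every $j\ge0$,
$$
	\cS(F_t-\Pi F_t)\ll_jt^dW^{-j}.
$$
\end{prop}
\begin{proof}
In the coordinates $(y,c)$ we have
$$
	\cD=(1-c^2)\partial_c^2+\frac{2\mu_f}{1+c}+\frac{2\mu_g}{1-c}.
$$
Put $\mu=1/4\pm t^2$. When $\cD-\mu$ is applied to $e^{it\xi(c)}$ times a smooth function, the terms in $t^2$ cancel, because $(c^2-1)\xi'(c)^2=\pm1$. By induction, $(\cD-\mu)^j\Psi_t$ is $e^{it\xi(c)}$ times a polynomial in $t$ of degree at most $j$, whose coefficients are fixed smooth functions supported where $\Psi_t$ is. Parts (b) and (c) of Lemma~\ref{lem:product} now give
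$$
	\cS\big((\Omega-\mu)^jF_t\big)\ll_jt^{d+j}.
$$
The operator $(1-\Pi)(\Omega-\mu)^{-j}$ commutes with $G$ and has norm at most $(tW)^{-j}$. Applying it to $(\Omega-\mu)^jF_t$ gives the result.
\end{proof}

\section{A rank inequality}\label{s:rank}

Let $N>q$ be a large parameter. In the rest of the paper, $n$ and $n'$ denote primes in $(N,2N]$, and $h$ denotes an integer in $[N/4,N]$. The product $nh$ determines $n$ and $h$, as $n$ is its largest prime factor. Define the matrix
$$
	\bD_t:=\big(D_t(nh)\big)_{n,h},
$$
and write $\|\cdot\|$ for the Hilbert-Schmidt norm of a matrix. The aim of this section is

\begin{thm}\label{thm:rank}
Fix $0<\epsilon\le1/20$. Let $t$ be large, $t^{\epsilon/20}\le N\le t$, and $W=N^\epsilon$. There is a matrix $\bM$ with $\|\bD_t-\bM\|\le1$ and
$$
	\rank\bM\le\cN^\pm\big([t-W,t+W]\big)+O(W^2).
$$
\end{thm}

\subsection{A proof of Theorem \ref{thm:rank}}

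Let $\Pi$ be as in Proposition~\ref{prop:support}. Since $W$ is at least a fixed positive power of $t$, we have $\cS(F_t-\Pi F_t)\ll t^{-11}$. Decompose $\Pi F_t$ according to \eqref{e:spectral}:
$$
	\Pi F_t=\sum_uF_u+\sum_\chi F_\chi.
$$
As $W\le t/2$, there is no constant component, and only forms $u\in\cB^\pm$ with $|t_u^2-t^2|\le tW$ occur. These satisfy $|t_u-t|\le W$. By Lemma~\ref{lem:product}(d), the number of non-zero $F_u$ is at most $\cN^\pm([t-W,t+W])$.

The $F_\chi$ vanish for the sign $-$. For the sign $+$, they have $\br$-spectrum in $[t-W,t+W]$. Let $j_0=\lceil W^2\rceil$, and let $p_{n,\chi}$ be the Taylor polynomial of degree $j_0-1$, at $r=t$, of the function $\chi(n)n^{ir}+\overline{\chi(n)}n^{-ir}$. On $[t-W,t+W]$ the remainder is at most
$$
	\frac{2(W\log n)^{j_0}}{j_0!}\le2\Big(\frac{e\log n}{W}\Big)^{j_0}\ll t^{-d-10}.
$$
Since $\cS(F_\chi)\le\cS(F_t)\ll t^d$, it follows from \eqref{e:eis} that the vector
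$$
	H_n:=\sum_u\lambda_u(n)F_u+\sum_\chi p_{n,\chi}(\br)F_\chi
$$
satisfies $\cS(T_nF_t-H_n)\ll t^{-10}$.

Every $H_n$ lies in the span of the $F_u$ and the $\br^jF_\chi$ with $0\le j<j_0$. This space does not depend on $n$, and its dimension is at most $\cN^\pm([t-W,t+W])+O(W^2)$. The same bound therefore holds for the rank of
$$
	\bM:=\big((nh)^{1/2}\rho_h(H_n)\big)_{n,h}.
$$
By \eqref{e:Drho} and Lemma~\ref{lem:rho}, we have $D_t(nh)=(nh)^{1/2}\rho_h(T_nF_t)$, and each entry of $\bD_t-\bM$ is $O(N^2t^{-10})$. Hence $\|\bD_t-\bM\|\ll N^3t^{-10}$, which proves the theorem. \qed

\section{Applications to non-vanishing}\label{s:applications}

To apply Theorem~\ref{thm:rank} we need to know that $\bD_t$ is not close to a matrix of small rank. Let $c_0>0$ be the absolute constant of Proposition~\ref{prop:count} below.

\begin{thm}\label{thm:lower}
Fix $0<\epsilon\le1/20$. Let $N$ be large, $Y\ge N^{12}/c_0$ and $T\in\R$. For all $t\in[T,T+Y]$ outside a set of measure $O(YN^{-\epsilon})$, every matrix $\bM$ with $\|\bD_t-\bM\|\le1$ satisfies
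$$
	\rank\bM\gg N^{1-11\epsilon}.
$$
\end{thm}

The proof uses only two properties of $\lambda=\lambda_f$ or $\lambda_g$, namely
\begin{equation}\label{e:moments}
	\sum_{m\le x}|\lambda(m)|^2\sim Cx\quad(C>0),\qquad\sum_{m\le x}|\lambda(m)|^4\ll_{\epsilon'} x^{1+\epsilon'}\quad(\epsilon'>0).
\end{equation}
The first is the theorem of Rankin and Selberg. The second is the Rankin-Selberg bound for the symmetric square lift of \cite{GJ78}.

We will also use the inequality
\begin{equation}\label{e:mean}
	\frac1Y\int_T^{T+Y}\Big|\sum_jw_je^{it\eta_j}\Big|^2dt\ll\sum_{|\eta_j-\eta_{j'}|\le1/Y}|w_jw_{j'}|,
\end{equation}
valid for finite sums with real $\eta_j$. To obtain it, insert the weight $(\sin(x/2)/(x/2))^2$, with $x=(t-T)/Y$, and extend the integral to $\R$.

\subsection{The large coefficients}

Write $D_t(\ell)=A_t(\ell)+B_t(\ell)$, where $A_t(\ell)$ consists of the terms of \eqref{e:D} with
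$$
	|\lambda_f(|m_1|)|\le N^\epsilon\quad\text{and}\quad|\lambda_g(|m_2|)|\le N^\epsilon.
$$
Let $\bD_t=\bA_t+\bB_t$ be the corresponding decomposition of the matrix. Indexing the terms by $a=m_1-m_2$, we have
\begin{equation}\label{e:A}
	A_t(\ell)=\sum_{a/\ell\in J}z(\ell,a)e^{it\xi(a/\ell)},\qquad|z(\ell,a)|\le N^{2\epsilon}.
\end{equation}
By \eqref{e:moments},
\begin{equation}\label{e:tail}
	\sum_{\substack{m\le6N^2\\|\lambda(m)|>N^\epsilon}}|\lambda(m)|^2\ll N^{2-3\epsilon/2}.
\end{equation}
Within one entry of $\bB_t$ the frequencies are $\gg N^{-2}$ apart, so only diagonal terms remain in \eqref{e:mean}. Each pair $(m_1,m_2)$ occurs in at most one entry. Thus \eqref{e:moments} and \eqref{e:tail} give
\begin{equation}\label{e:B}
	\frac1Y\int_T^{T+Y}\|\bB_t\|^2\,dt\ll N^{4-3\epsilon/2}.
\end{equation}

\subsection{The main term}

\begin{lem}\label{lem:sigma}
We have
$$
	\sigma:=\sum_{n,h}\sum_a|z(nh,a)|^2\gg\frac{N^4}{\log N}.
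$$
\end{lem}
\begin{proof}
Put $\theta_1=3(1+c_*)/8$ and $\theta_2=3(1-c_*)/8$, which are non-zero. Let $I_i$ be the set of integers $m$ with $|m/N^2-\theta_i|\le\theta$, for a small fixed $\theta>0$. If $m_i\in I_i$, then $N^2/2\le m_1+m_2\le N^2$, and the factor $V$ in \eqref{e:D} equals $1$. If in addition $n$ divides $m_1+m_2$, then the quotient lies in $[N/4,N]$.

Let $\omega_1(m)=|\lambda_f(|m|)|^2$ if $m\in I_1$ and $|\lambda_f(|m|)|\le N^\epsilon$, and let $\omega_1(m)=0$ otherwise. Define $\omega_2$ from $g$ and $I_2$ in the same way, and put $S_i(x)=\sum_m\omega_i(m)e^{2\pi imx}$. Then
$$
	\sigma\ge\sum_n\sum_{n\mid m_1+m_2}\omega_1(m_1)\omega_2(m_2)=\sum_n\frac1n\sum_{j\bmod n}S_1(j/n)S_2(j/n).
$$
By \eqref{e:moments} and \eqref{e:tail} we have $S_i(0)\gg N^2$, so the terms $j=0$ contribute $\gg N^4/\log N$. The other fractions $j/n$ are at least $1/(4N^2)$ apart modulo $1$. By the large sieve inequality \cite[Theorem 7.7]{IK04} and \eqref{e:moments},
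$$
	\sum_n\sum_{j=1}^{n-1}|S_i(j/n)|^2\ll N^2\sum_m\omega_i(m)^2\ll N^{4+\epsilon}.
$$
By Cauchy-Schwarz these fractions contribute $O(N^{3+\epsilon})$.
\end{proof}

\subsection{A proof of Theorem \ref{thm:lower}}

For given $n,n'$, let $\cP=\cP(n,n')$ be the set of integer triples $P=(a,a',h)$ such that
\begin{equation}\label{e:P}
	N/4\le h\le N,\qquad c:=\frac a{nh}\in J,\qquad c':=\frac{a'}{n'h}\in J.
\end{equation}
Put
\begin{equation}\label{e:eta}
	\eta(P):=\xi(c)-\xi(c'),\qquad\cP^*:=\{P\in\cP:\eta(P)\ne0\}.
\end{equation}
By \eqref{e:A}, the $(n,n')$ entry of $\bA_t\bA_t^*$ is
$$
	\sum_{P\in\cP}z(nh,a)\overline{z(n'h,a')}\,e^{it\eta(P)}=M(n,n')+R_t(n,n'),
$$
where $M$ is the sum over $\eta(P)=0$ and $R_t$ is the sum over $\cP^*$.

The equation $\eta(P)=0$ says that $an'=a'n$. For $n=n'$ it has $O(N^3)$ solutions. For $n\ne n'$ it forces $n\mid a$, and has $O(N^2)$ solutions. Hence
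$$
	\sum_nM(n,n)=\sigma,\qquad\sum_{n,n'}|M(n,n')|^2\ll N^{7+8\epsilon}.
$$
By \eqref{e:mean} and Proposition~\ref{prop:count}, with $\delta=1/Y$, we have for all $n,n'$
$$
	\frac1Y\int_T^{T+Y}|R_t(n,n')|^2\,dt\ll N^{5+9\epsilon}.
$$
Together with \eqref{e:B}, this shows that outside a set of $t$ of measure $O(YN^{-\epsilon})$,
$$
	\|\bB_t\|^2\le N^{4-\epsilon/2},\qquad\sum_n|R_t(n,n)|^2\le N^{6+10\epsilon},\qquad\sum_{n,n'}|R_t(n,n')|^2\le N^{7+10\epsilon}.
$$
For such $t$, Cauchy-Schwarz and Lemma~\ref{lem:sigma} give
\begin{equation}\label{e:norms}
	\|\bA_t\|^2=\sigma+O(N^{7/2+5\epsilon})\gg\frac{N^4}{\log N},\qquad\|\bA_t\bA_t^*\|\ll N^{7/2+5\epsilon}.
\end{equation}

Now let $\bM$ have rank $r$, with $\|\bD_t-\bM\|\le1$, and let $\mathbf Q$ be the orthogonal projection onto its column space. Then $(1-\mathbf Q)\bA_t=(1-\mathbf Q)(\bD_t-\bM-\bB_t)$ and $\|\mathbf Q\|=\sqrt r$. Therefore
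$$
	\|\bA_t\|^2=\tr(\mathbf Q\bA_t\bA_t^*)+\|(1-\mathbf Q)\bA_t\|^2\le\sqrt r\,\|\bA_t\bA_t^*\|+(1+\|\bB_t\|)^2.
$$
The last term is $O(N^{4-\epsilon/2})$. By \eqref{e:norms} we get $\sqrt r\gg N^{1/2-5\epsilon}/\log N$, and the theorem follows. \qed

\subsection{A proof of Theorem \ref{thm:local}}

Take $N=(c_0Y)^{1/12}$. For $T$ large and $t\in[T,T+Y]$ we have $t^{\epsilon/20}\le N\le t$. Apply Theorem~\ref{thm:lower} to the matrix $\bM$ provided by Theorem~\ref{thm:rank}. Outside a set of $t$ of measure $O(Y^{1-\epsilon/12})$, we find that
$$
	\cN^\pm\big([t-N^\epsilon,t+N^\epsilon]\big)+O(N^{2\epsilon})\gg N^{1-11\epsilon}.
$$
Since $2\epsilon<1-11\epsilon$, the count on the left is $\gg Y^{1/12-11\epsilon/12}$. As $N\le Y$, this proves the theorem. \qed

\subsection{A proof of Theorem \ref{thm:main}}

We may assume $\epsilon\le1/20$. Apply Theorem~\ref{thm:local} with $\epsilon/3$ in place of $\epsilon$, and integrate over $t\in[T+Y/3,T+2Y/3]$. Each form that is counted has $t_u\in[T,T+Y]$, and is counted for a set of $t$ of measure at most $2Y^{\epsilon/3}$. Thus for $T$ large
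$$
	2Y^{\epsilon/3}\,\cN^\pm\big([T,T+Y]\big)\ge\frac Y4\cdot Y^{1/12-\epsilon/3},
$$
which gives the stated bound. \qed

\section{Upper bounds}\label{s:upper}

It remains to bound the number of near coincidences among the frequencies $\eta(P)$. Throughout this section $n$ and $n'$ are fixed, possibly equal, and $\cP$, $\cP^*$ and $\eta$ are as in \eqref{e:P} and \eqref{e:eta}.

\begin{prop}\label{prop:count}
There is an absolute constant $c_0>0$ such that, for $0<\delta\le c_0N^{-12}$ and every $\epsilon>0$,
$$
	\#\big\{(P_1,P_2)\in\cP^*\times\cP^*:|\eta(P_1)-\eta(P_2)|\le\delta\big\}\ll_\epsilon N^{5+\epsilon},
$$
uniformly in $n$ and $n'$.
\end{prop}

As $\cP$ has $\asymp N^5$ elements, this says that the count is essentially that of the diagonal. We will show that the partners of a given $P_1$ lie on a rational conic, and that this conic usually has very few small points.

\subsection{Two lemmas on binary quadratic forms}

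Let $Q$ be an integral binary quadratic form with discriminant $\Delta\ne0$ and non-zero leading coefficient. For $x,x'\in\Z^2$, let $x\wedge x'$ denote their determinant. The first lemma is standard.

\begin{lem}\label{lem:divisor}
Let $M\ne0$ and $B\ge2$, and suppose that $M$ and the coefficients of $Q$ are at most $B$ in absolute value. Then $Q(x)=M$ has $O_\epsilon(B^\epsilon)$ solutions $x\in\Z^2$ with $|x|\le B$.
\end{lem}
\begin{proof}
Completing the square gives an equation $v^2-\Delta w^2=M'\ne0$, with all quantities of size $B^{O(1)}$. If $\Delta$ is a square, apply the divisor bound. Otherwise $v+w\sqrt\Delta$ generates an ideal of $\Q(\sqrt\Delta)$ dividing $M'$. There are $O(B^{\epsilon/2})$ such ideals, and each has $O(\log B)$ generators whose conjugates are both of size $B^{O(1)}$.
\end{proof}

\begin{lem}\label{lem:classes}
Let $\gamma\ne0$ be an integer with $\tau(\gamma)$ positive divisors. The primitive solutions $(x,w)\in\Z^2\times\Z$ of $Q(x)+\gamma w^2=0$ fall into at most $\tau(\gamma)^2$ classes, such that
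$$
	\gamma\mid4\Delta\,(x\wedge x')
$$
whenever $(x,w)$ and $(x',w')$ lie in the same class.
\end{lem}
\begin{proof}
Write $x=jx_0$, with $j\ge1$ and $x_0$ primitive. As $(j,w)=1$, we have $j^2\mid\gamma$, and $M:=\gamma/j^2$ divides $Q(x_0)$. Let $\langle x,x'\rangle=Q(x+x')-Q(x)-Q(x')$. Choose $x_1$ with $x_0\wedge x_1=1$, and put $\varrho=\langle x_0,x_1\rangle$. Computing in the basis $x_0,x_1$, we find
$$
	\varrho^2\equiv\Delta,\qquad\langle x_0,v\rangle\equiv\varrho\,(x_0\wedge v)\pmod M
$$
for all $v\in\Z^2$. If a second solution has the same $j$, then the symmetry of $\langle x_0,x_0'\rangle$ gives
\begin{equation}\label{e:rhorho}
	M\mid(\varrho+\varrho')(x_0\wedge x_0').
\end{equation}

Let $p$ be a prime with $v_p(M)>v_p(4\Delta)$. By Hensel's lemma, there is exactly one square root $s_p\in\Z_p$ of $\Delta$ with $v_p(\varrho-s_p)>v_p(2s_p)$. Classify the solutions by $j$ and by these roots $s_p$. There are at most $\tau(\gamma)^2$ classes. Within a class, and for these primes,
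$$
	v_p(\varrho+\varrho')=v_p(2s_p)\le v_p(4\Delta).
$$
So \eqref{e:rhorho} gives $v_p(M)\le v_p(4\Delta\,(x_0\wedge x_0'))$. At all other primes this inequality is trivial. Multiplying by $j^2$ completes the proof.
\end{proof}

\subsection{Reduction to a conic}

Put $\nu=nn'$, so that $N^2<\nu\le4N^2$. For $P\in\cP$ define
$$
	X(P)=c^2+c'^2,\qquad Z(P)=cc',\qquad\Phi_P(s)=s^2-2Z(P)s+X(P)-1.
$$
Let $s(P)=\cosh\eta(P)$ for the sign $+$, and $s(P)=\cos\eta(P)$ for the sign $-$. By \eqref{e:xi} and the addition formula,
\begin{equation}\label{e:s}
	s(P)=cc'\mp\sqrt{(c^2-1)(c'^2-1)},\qquad\text{and so}\qquad\Phi_P(s(P))=0.
\end{equation}
Since $c-c'\in(\nu h)^{-1}\Z$ and $|\eta(P)|<1$, we have for $P\in\cP^*$
\begin{equation}\label{e:etasize}
	|\eta(P)|\asymp|c-c'|\gg N^{-3},\qquad|s(P)^2-1|\asymp\eta(P)^2.
\end{equation}
By a \emph{ray} we mean a half-line from the origin in $\R^3$. The numbers $c$, $c'$, $\eta(P)$ and $s(P)$ depend only on the ray through $P$.

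Fix $P_1\in\cP^*$. Write $\eta=\eta(P_1)$ and $s=s(P_1)$, and let
$$
	\cC(P_1):=\{P\in\cP^*:|\eta(P)-\eta|\le\delta\}.
$$

\begin{lem}\label{lem:conic}
Suppose that $c_0$ is sufficiently small and that $\cC(P_1)$ is not contained in a ray. Then there are integers $\alpha,\beta,\gamma\ll N^{10}$, with $\alpha\gamma\ne0$, such that all points of $\cC(P_1)$ satisfy
\begin{equation}\label{e:conic}
	Q(a,a')+\gamma h^2=0,\qquad Q(a,a'):=\alpha n'^2a^2+\beta aa'+\alpha n^2a'^2.
\end{equation}
The discriminant $\Delta$ of $Q$ is non-zero, and the integer $\kappa:=\Delta-4\alpha\gamma$ satisfies
\begin{equation}\label{e:kappa}
	|\kappa|\ll\frac{|\gamma|\,\delta N^6}{|\eta|}.
\end{equation}
If $s$ is irrational, then $\kappa\ne0$.
\end{lem}
\begin{proof}
Let $P\in\cC(P_1)$. By \eqref{e:etasize} we have $\delta<|\eta|/2$. Hence $\eta(P)$ has the sign of $\eta$, and $s(P)-s\ll|\eta|\delta$. It follows from \eqref{e:s} that $\Phi_P(s)\ll|\eta|\delta$, that is,
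\begin{equation}\label{e:line}
	X(P)=2sZ(P)+1-s^2+O(|\eta|\delta).
\end{equation}
Consider the integer vectors
$$
	\bv(P):=\big(n'^2a^2+n^2a'^2,\ aa',\ h^2\big)=h^2\big(\nu^2X(P),\ \nu Z(P),\ 1\big).
$$
By \eqref{e:line}, the determinant of any three of them is $O(N^6\nu^3\delta)=O(c_0)$. It is an integer, so it vanishes when $c_0$ is small.

Suppose that $Z(P)=Z(P_1)$. Then $X(P)-X(P_1)\ll\delta$, while this difference is a rational number with denominator at most $16N^8$. So $X(P)=X(P_1)$. Now $X$ and $Z$ determine $c+c'$ and $|c-c'|$, and the sign of $\eta$ determines that of $c-c'$. Thus $P$ lies on the ray through $P_1$. By hypothesis there is therefore a point $P_2\in\cC(P_1)$ with $Z(P_2)\ne Z(P_1)$.

Let $(\alpha,\beta,\gamma)$ be the cross product of $\bv(P_1)$ and $\bv(P_2)$, taken in the order that makes $\alpha>0$. Its entries are $O(N^{10})$, and \eqref{e:conic} expresses the vanishing of the determinants above. If $h_i$ is the last coordinate of $P_i$, then
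\begin{equation}\label{e:alpha}
	\alpha=\nu h_1^2h_2^2\,|Z(P_1)-Z(P_2)|\le4N^6|Z(P_1)-Z(P_2)|.
\end{equation}
Define rational numbers $s_0$ and $z_0$ by $\beta=-2\alpha\nu s_0$ and $\gamma=\alpha\nu^2z_0$. Then \eqref{e:conic} reads
\begin{equation}\label{e:exactline}
	X(P)=2s_0Z(P)-z_0,
\end{equation}
and $\Delta=4\alpha^2\nu^2(s_0^2-1)$. Comparing \eqref{e:line} with \eqref{e:exactline} at $P_1$ and $P_2$, and using \eqref{e:alpha}, we get
\begin{equation}\label{e:s0}
	s_0-s\ll\frac{|\eta|\,\delta N^6}{\alpha}.
\end{equation}
By \eqref{e:exactline} at $P_1$, and since $\Phi_{P_1}(s)=0$,
\begin{equation}\label{e:z0}
	s_0^2-1-z_0=\Phi_{P_1}(s_0)\ll|s_0-s|.
\end{equation}

By \eqref{e:etasize}, the right side of \eqref{e:s0} is $O(c_0\eta^2)$. So both $|s_0^2-1|$ and $|z_0|$ are $\asymp\eta^2$. In particular $\Delta\ne0$ and $|\gamma|\asymp\alpha\nu^2\eta^2$. Next, \eqref{e:s0} and \eqref{e:z0} give
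$$
	\kappa=4\alpha^2\nu^2\Phi_{P_1}(s_0)\ll\alpha\nu^2|\eta|\,\delta N^6,
$$
which is \eqref{e:kappa}. Finally, if $\kappa=0$, then the rational quadratic polynomial $\Phi_{P_1}$ has the rational root $s_0$, so its root $s$ is rational as well.
\end{proof}

\subsection{The estimation of $\cC(P_1)$}

\begin{lem}\label{lem:cluster}
For every $P_1\in\cP^*$ we have $\#\cC(P_1)\ll N^{1+\epsilon}$. If $s(P_1)$ is irrational, then $\cC(P_1)$ is contained in $O(N^\epsilon)$ rays.
\end{lem}
\begin{proof}
Both claims are clear if $\cC(P_1)$ lies on one ray, so we may use Lemma~\ref{lem:conic}. For each $h$, equation \eqref{e:conic} has $O(N^\epsilon)$ solutions in $\cP$, by Lemma~\ref{lem:divisor}. This proves the first claim.

For the second, represent each ray meeting $\cC(P_1)$ by its primitive integer point $(x,w)$, so that $x=w(nc,n'c')$ and $1\le w\le N$. These points solve \eqref{e:conic}, and fall into $O(N^\epsilon)$ classes by Lemma~\ref{lem:classes}. Let $(x,w)$ and $(\tilde x,\tilde w)$ lie in one class. As $\Delta\equiv\kappa\pmod\gamma$, we have $\gamma\mid4\kappa\,(x\wedge\tilde x)$. On the other hand, by \eqref{e:etasize},
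$$
	x\wedge\tilde x=\nu w\tilde w\,\big(c(\tilde c'-\tilde c)+\tilde c(c-c')\big)\ll N^4|\eta|.
$$
So by \eqref{e:kappa},
$$
	4\kappa\,(x\wedge\tilde x)\ll|\gamma|\,\delta N^{10}\le c_0N^{-2}|\gamma|.
$$
This multiple of $\gamma$ must be zero. Since $\kappa\ne0$, the vectors $x$ and $\tilde x$ are proportional, and by \eqref{e:conic} the two rays coincide. Thus each class contains at most one of our rays.
\end{proof}

\subsection{A proof of Proposition \ref{prop:count}}

First consider pairs in which at least one point has $s(P)$ rational. By \eqref{e:s}, such a point satisfies
$$
	(a^2-n^2h^2)(a'^2-n'^2h^2)=w^2
$$
for some integer $w\ll N^4$. Fix $a$ and $h$, in $O(N^3)$ ways, and put $K=a^2-n^2h^2\ne0$. The equation becomes $Ka'^2-w^2=Kn'^2h^2$, which has $O(N^\epsilon)$ solutions in our range by Lemma~\ref{lem:divisor}. So there are $O(N^{3+\epsilon})$ such points. By the first part of Lemma~\ref{lem:cluster}, they belong to $O(N^{4+2\epsilon})$ pairs.

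Now consider pairs in which both values of $s$ are irrational. For a ray $R$, let $|R|$ be the number of points of $\cP^*$ on it. Call two rays related if they carry such a pair. This relation is symmetric, and by Lemma~\ref{lem:cluster} each ray is related to $O(N^\epsilon)$ rays. The number of pairs is therefore at most
$$
	\sum_{R,R'\text{ related}}|R|\,|R'|\le\sum_{R,R'\text{ related}}\frac{|R|^2+|R'|^2}2\ll N^\epsilon\sum_R|R|^2.
$$
If the primitive point of $R$ has last coordinate $w$, then $|R|\le N/w$. For given $w$, there are $O(N^2w^2)$ such rays meeting $\cP$. Hence
$$
	\sum_R|R|^2\ll\sum_{w\le N}N^2w^2\Big(\frac Nw\Big)^2\le N^5.
$$
This proves Proposition~\ref{prop:count}, and with it Theorems~\ref{thm:lower}, \ref{thm:local} and~\ref{thm:main}. \qed

\end{document}
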